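\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\newcommand\R{\mathbb R}
\newcommand\N{\mathbb N}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\e{\mathrm e}
\newcommand\La{\Lambda}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cH{\mathcal H}
\newcommand\cN{\mathcal N}
\newcommand\cU{\mathcal U}
\newcommand\cV{\mathcal V}
\newcommand\cW{\mathcal W}
\newcommand\cX{\mathcal X}
\newcommand\hR{\widehat R}
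\newcommand\tH{\widetilde H}
\newcommand\fn{\mathfrak n}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\scal}[1]{\langle #1\rangle}

\begin{document}

\title[Logarithmic light cone at every disorder]{The logarithmic light cone of the random XXZ spin chain at every disorder strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The random XXZ chain is shown to have a logarithmic light cone in every fixed energy interval, for every anisotropy $\Delta>1$ and every disorder strength $\lambda>0$, in finite and infinite volume. Earlier results required $\lambda\Delta^2$ to exceed an energy-dependent threshold. The proof rests on a nonperturbative localization estimate, which also gives pure point spectrum at all energies. If the interval contains the two-particle spectrum, the logarithm is shown to be optimal.
\end{abstract}

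\maketitle
\tableofcontents

\section{Introduction}

On the line, an arbitrarily weak random potential localizes a single quantum particle. The effect of an interaction is delicate already for two particles, whose localization length can be much larger than that of one \cite{Shep}. The rigorous theory of $N$-particle localization \cite{AW,CS} is perturbative: the disorder must be strong, or the interaction weak, in a way that depends on $N$.

The random XXZ spin-$\frac12$ chain, with anisotropy $\Delta>1$ and disorder strength $\lambda>0$, is the standard model of many-body localization. Its mathematical study began in the droplet spectrum, with proofs of localization \cite{BW,EKS1} and of a time-independent bound on the spreading of information \cite{EKS3}. Elgart and Klein then treated an arbitrary fixed energy interval $[0,E]$. They proved quasi-locality of the resolvent \cite{EK22} and deduced slow propagation of information on finite chains, with an error that grows polynomially in time and volume \cite[Theorem 2.6]{EK24}. For the infinite chain they obtained spectral localization \cite{EK25} and, in \cite[Theorem 2.1]{EK26}, slow propagation with error $C_E\scal t^{\kappa_E}\e^{-m_E\ell}$ at distance $\ell$. The last result is the strongest one we know of.

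All four papers assume $\lambda\Delta^2\ge D_E$, with a threshold depending on $E$. They also leave open whether the growth in time is really present. We remove the assumption and, for large fixed $E$, settle that question. The precise statements are Theorems \ref{thm:main} and \ref{thm:sharp}.

\begin{theorem*}[Logarithmic light cone, informal]
Let $\Delta>1$, $\lambda>0$ and $E\ge0$ be arbitrary, and let $P_E$ be the spectral projection of the finite or infinite chain onto $[0,E]$. For every observable $T$ supported on an interval there is an observable $T_t$, supported within distance $\ell$ of that interval, such that
\[
\E\norm{P_E(\e^{itH}T\e^{-itH}-T_t)P_E}\le C\norm T\scal t\,\e^{-m\ell}.
\]
If $E\ge4+2\lambda$, then for a single spin operator on the infinite chain and large $\ell$ the best possible error is at least $\ell^{-10}$ at some time $t\le\e^{C\ell}$.
\end{theorem*}

The main task is to prove quasi-locality without a small parameter. The new step is Lemma \ref{lem:wall}. We consider a unit vector of scattering amplitudes and reveal the random field site by site. The resulting martingale is bounded, so one of its increments is small. That increment is an analytic function of the field at one site, so it remains small when this field is made large and imaginary. Such a field is a hard wall and reflects everything. Hence the actual sample reflects almost everything. This gives only a very slow decay, but in one dimension it is enough to start a finite-volume criterion.

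Barriers have long been used to exclude transport on the line \cite{SS,JM,JS}. Ours lies outside the support of the disorder, and the rigidity used to reach it is in the spirit of Kotani theory \cite{Kot}. The surrounding argument uses known tools: fractional moments and finite-volume criteria \cite{AM,ASFH,AENSS}, the decoupling of configurations of large diameter from \cite{AW}, and the induction on the energy and the modified resolvent of \cite{EK22}. To pass to the dynamics we cut the chain inside an empty window, as in \cite{EK24}. An energy filter replaces the induction used there and yields a bounded approximant. The lower bound makes rigorous the dephasing mechanism described in \cite{SPA}. It is an effect of the interaction, since the random XY chain obeys a time-independent bound \cite{HSS}.

Our constants deteriorate as $E\to\infty$, $\lambda\to0$ or $\Delta\to1$, and we make no claim about positive energy density. We do not determine the best rate $m$, and we do not prove the lower bound for $E<4+2\lambda$.

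Section \ref{sec:model} contains the model and the results, and Section \ref{sec:key} the basic estimates. Quasi-locality is proved in Section \ref{sec:loc}, the light cone in Section \ref{sec:prop}, and its optimality in Section \ref{sec:sharp}.

The letters $C,c,\xi$ denote positive constants that may change at each occurrence. Unless stated otherwise they depend only on the energy $E$ and on the parameters $\Delta_0,\lambda_0,\mu$ introduced below.

\section{The model, localization, and the main results}\label{sec:model}

\subsection{Model description}
Let $\La\subset\Z$. A \emph{configuration} is a finite set $X\subset\La$, the positions of the down spins, or particles. Its \emph{clusters} are its maximal subintervals. The Hilbert space $\cH_\La$ has the orthonormal basis $\{\phi_X\}$, and $\Omega=\phi_\emptyset$ is the vacuum. The operator $\sigma_x^-$ creates a particle at $x$, its adjoint is $\sigma_x^+$, and $\cN_x=\sigma_x^-\sigma_x^+$. The Hamiltonian is that of \cite{EK24}:
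\begin{gather*}
H^\La=\sum_{\{x,x+1\}\subset\La}h_{x,x+1}+\sum_{x\in\La}(1+\lambda\omega_x)\cN_x
=-\tfrac1{2\Delta}\boldsymbol\Delta+\cW+\lambda V,\\
h_{x,x+1}=-\cN_x\cN_{x+1}-\tfrac1{2\Delta}(\sigma_x^+\sigma_{x+1}^-+\sigma_x^-\sigma_{x+1}^+).
\end{gather*}
Here $\cW$ counts clusters and $V=\sum_x\omega_x\cN_x$. The operator $\boldsymbol\Delta$ is the adjacency matrix for \emph{hops}, that is, moves of one particle to an empty neighboring site. The $\omega_x$ are independent, with a common distribution $\mu$ that has a bounded density $\rho$ and satisfies $\{0,1\}\subset\supp\mu\subset[0,1]$.

We fix $\Delta_0>1$ and $\lambda_0>0$, assume only that $\Delta\ge\Delta_0$ and $\lambda\ge\lambda_0$, and put $g=1-1/\Delta_0$. A configuration with $j$ clusters admits at most $2j$ hops, so
\begin{equation}\label{eq:pos}
H^\La\ge g\cW+\lambda V .
\end{equation}
Thus $H^\La\Omega=0$, and $H^\La\ge g$ on $\Omega^\perp$. The particle number is conserved, and $H^\La$ is bounded on each $N$-particle sector. Also $\norm{h_{x,x+1}\psi}\le\norm{\cN_x\psi}+\norm{\cN_{x+1}\psi}$.

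For $S\subset\Z$ let $[S]_r=\{x\in\Z:\dist(x,S)\le r\}$ and $[x]_r=[\{x\}]_r$. Let $P_+^S$ project onto the configurations with no particle in $S$, and let $P_-^S=1-P_+^S$. An observable is \emph{supported} in $S$ if it acts trivially on the spins outside $S$. For $\Theta\subset\La$ we regard $\cH_\Theta$ as the subspace $\Ran P_+^{\La\setminus\Theta}$, on which $H^\Theta$ is the compression of $H^\La$. We write
\begin{gather*}
R_z^\La=(H^\La-z)^{-1},\qquad G_z^\La(X,Y)=\scal{\phi_X,R_z^\La\phi_Y}=G_z^\La(Y,X),\\
P_E^\La=\chi_{[0,E]}(H^\La),\qquad\tau_t^\La(T)=\e^{itH^\La}T\e^{-itH^\La},\qquad \scal t=(1+t^2)^{1/2},
\end{gather*}
and drop $\La$ and $z$ when they are clear. The Hausdorff distance between nonempty configurations is denoted by $d_H$.

\subsection{Quasi-locality for all parameters}

\begin{theorem}[Quasi-locality]\label{thm:loc}
For every $E\in\R$ there are $C,\xi,c>0$ such that
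\begin{equation}\label{eq:QL}
\E\norm{\cN_xR_z^\La P_+^{[x]_r}}^{1/2}\le C\abs\La^\xi\e^{-cr}
\end{equation}
for all finite intervals $\La$, all $x\in\La$ and $r\ge0$, and all nonreal $z$ with $\Rea z\le E$.
\end{theorem}

This is the estimate of \cite[Theorem 2.4]{EK22} without the condition on $\lambda\Delta^2$. We denote the assertion of the theorem for a given $E$ by $(\mathrm Q_E)$. Together with a criterion from \cite{EK25} it gives the following.

\begin{corollary}[Complete localization]\label{cor:loc}
Let $\Delta>1$ and $\lambda>0$. Almost surely $H^\Z$ has pure point spectrum. For every $E\ge0$ there are $C,c>0$, which may depend on $\Delta$ and $\lambda$, such that
\begin{equation}\label{eq:dyn}
\E\sup_{\abs f\le\chi_{[0,E]}}\abs{\scal{\phi_X,f(H^\La)\phi_Y}}\le C\e^{-c\,d_H(X,Y)}
\end{equation}
for $\La=\Z$ or a finite interval and all nonempty $X,Y\subset\La$. The supremum is over Borel functions.
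\end{corollary}

In particular, any fixed number of particles is localized at all energies by any positive amount of disorder.

\subsection{The light cone}

\begin{theorem}[Slow propagation of information]\label{thm:main}
For every $E\ge0$ there are $C,m>0$, depending only on $E,\Delta_0,\lambda_0,\mu$, with the following property. Let $\La\subset\Z$ be a finite or infinite interval, and let $T$ be supported in a finite interval $\cX\subset\La$, with $\norm T\le1$. For all $t\in\R$ and $\ell\in\N$ there is a random observable $T_t$, supported in $[\cX]_\ell\cap\La$, such that $\norm{T_t}\le C$ and
\begin{equation}\label{eq:main}
\E\norm{P_E^\La(\tau_t^\La(T)-T_t)P_E^\La}\le C\scal t\,\e^{-m\ell}.
\end{equation}
\end{theorem}

For the converse take $\La=\Z$ and set
\[
\cD_x(t,\ell)=\inf\big\{\norm{P_E(\tau_t(\sigma_x^-)-T')P_E}:\ T'\text{ is supported in }[x]_\ell\big\}.
\]

\begin{theorem}[Optimality of the logarithm]\label{thm:sharp}
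Let $\Delta>1$, $\lambda>0$ and $E\ge4+2\lambda$. There is $C=C(\Delta,\lambda,\mu)$ such that for every sufficiently large $\ell$,
\[
\E\,\cD_0(t,\ell)\ge\ell^{-10}\quad\text{for some }t\in[0,\e^{C\ell}].
\]
\end{theorem}

Consequently, for these $E$ the factor $\scal t$ in \eqref{eq:main} cannot be replaced by a function of order $\scal t^{o(1)}$, whatever the rate $m>0$.

\section{Key ingredients}\label{sec:key}

\subsection{Deterministic quasi-locality}
Define $a>0$ by $\cosh a=(\Delta_0+1)/2$. The following is a Combes--Thomas bound of the type used in \cite{EKS1}.

\begin{lemma}\label{lem:CT}
Let $\cU$ be bounded, real, and diagonal in the basis $\{\phi_X\}$. Suppose that $\frac g2\cW+\lambda V+\cU\ge b$ on an $N$-particle sector of $\cH_\La$. Let $\Pi,\Pi'$ project onto two sets of $N$-particle configurations that are at least $r$ hops apart. Then for $\Rea z\le b-1$ and $u\ge0$,
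\[
\norm{\Pi(H^\La+\cU-z)^{-1}\Pi'}\le\e^{-ar},\qquad\norm{\Pi\e^{-u(H^\La+\cU)}\Pi'}\le\e^{-ar-ub}.
\]
\end{lemma}

\begin{proof}
Let $\varrho(X)$ be the minimum of $r$ and the number of hops from $X$ to the second set. The real part of $\e^{a\varrho}\boldsymbol\Delta\e^{-a\varrho}$ has entries between $0$ and $\cosh a$ times those of $\boldsymbol\Delta$. It is therefore bounded above by $2(\cosh a)\cW$. Since $1-(\cosh a)/\Delta\ge g/2$, we get $\Rea\big(\e^{a\varrho}(H^\La+\cU)\e^{-a\varrho}\big)\ge b$. Both bounds follow.
\end{proof}

One hop changes $\dist(x,X)$ and $d_H(X,Y)$ by at most one. Taking $\cU=0$ and $b=0$ gives
\begin{equation}\label{eq:base}
\norm{\cN_xR_z^\La P_+^{[x]_r}}\le\e^{-ar}\quad\text{for }\Rea z\le-1 .
\end{equation}

Given $E>-1$, fix $k\in\N$ with $\frac g2(k+1)\ge E+1$. Let $\cC$ be the family of nonempty configurations with at most $k$ clusters, and let $Q$ be the corresponding projection. A finite set $S$ contains at most $\abs S^{2k}$ members of $\cC$, since each is determined by the endpoints of its clusters. On $\Omega^\perp$, Lemma \ref{lem:CT} applies with $\cU=(E+1)Q$ and $b=E+1$ to
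\[
\hR=(H^\La+(E+1)Q-z)^{-1},\qquad\Rea z\le E,
\]
and we have
\begin{equation}\label{eq:res}
R=\hR+(E+1)\hR QR=\hR+(E+1)RQ\hR .
\end{equation}
By the min-max principle, for finite $\La$ the operator $H^\La$ has at most $\abs\La^{2k}$ eigenvalues in $(0,E+1)$.

\subsection{A priori bounds}
The next estimate is standard; see \cite{AENSS,AW}.

\begin{lemma}\label{lem:apriori}
Let $\La$ be finite, $z\notin\R$, $0<s<1$, and $x,y\in\La$ (possibly equal). For fixed vectors $u\in\Ran\cN_x$ and $v\in\Ran\cN_y$, the average of $\abs{\scal{u,R_z^\La v}}^s$ over $\omega_x,\omega_y$ is at most $C_s\norm u^s\norm v^s$. In particular,
\begin{equation}\label{eq:apriori}
\E\abs{G_z^\La(X,Y)}^s\le C_s\quad\text{for nonempty }X,Y.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\Ima z>0$. By homogeneity and polarization it suffices to treat $u=v=w$, a unit vector in $\Ran P_-^{\{x,y\}}$. Let
\[
f(\zeta)=\Big\langle w,\Big(H^\La+\lambda\zeta\sum_{j\in\{x,y\}}\cN_j-z\Big)^{-1}w\Big\rangle .
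\]
On $\Ima\zeta\le0$ this function is bounded and analytic, with $\Ima f>0$. Moreover $\abs{f(-i)}^2\le\Ima f(-i)/\lambda$, so $\abs{f(-i)}\le1/\lambda$. The harmonic function $\Rea(-if)^s$ dominates $\cos(\pi s/2)\abs f^s$, and Poisson's formula at $-i$ gives $\int_{-1}^1\abs f^s\le C_s$. Since $\rho$ is bounded, the claim follows by integrating first in the direction that shifts $\omega_x$ and $\omega_y$ together.
\end{proof}

Let $J$ be a finite interval. If $j$ is the least integer with $U\subset[J]_j$, then $\norm{P_+^{\La\setminus J}\hR\phi_U}\le\e^{-aj}$. Summing over $U\in\cC$ in \eqref{eq:res} and using \eqref{eq:apriori}, we obtain, for finite $\La$, nonempty $Y$, and nonreal $z$ with $\Rea z\le E$,
\begin{equation}\label{eq:vec}
\E\norm{P_+^{\La\setminus J}R_z^\La\phi_Y}^{1/2}\le C\abs J^{2k}.
\end{equation}

\subsection{Decoupling}
Particles in a decoupled region lower the energy available elsewhere by at least $g$. This drives the induction.

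\begin{lemma}\label{lem:spect}
Let $J$ be a finite interval, $J'$ a finite set with $\dist(J,J')\ge2$, $x\in J$, and $z$ nonreal with $\Rea z\le E$. If $(\mathrm Q_{E-g})$ holds, then
\[
\E\norm{\cN_xR_z^{J\cup J'}P_+^{[x]_r\cap J}P_-^{J'}}^{1/2}\le C\abs{J\cup J'}^\xi\e^{-cr}.
\]
If $(\mathrm Q_E)$ holds, the same is true without the factor $P_-^{J'}$.
\end{lemma}

\begin{proof}
We have $H^{J\cup J'}=H^J+H^{J'}$. Diagonalizing $H^{J'}$, the norm is the maximum of $\norm{\cN_xR^J_{z-\nu}P_+^{[x]_r}}$ over the nonzero eigenvalues $\nu$ of $H^{J'}$. These are at least $g$ and independent of the field in $J$. For $\nu\ge E+1$ use \eqref{eq:base}. There are at most $\abs{J'}^{2k}$ other eigenvalues, and $(\mathrm Q_{E-g})$ applies to each. Without $P_-^{J'}$ the only additional term is $\nu=0$.
\end{proof}

\section{Proof of quasi-locality}\label{sec:loc}

By \eqref{eq:base}, $(\mathrm Q_{-1})$ holds. We fix $E>-1$, assume $(\mathrm Q_{E-g})$, and prove $(\mathrm Q_E)$. For nonempty configurations $X,Y$ and $y\in\Z$ set
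\[
\gamma(X,Y)=\sup\E\abs{G_z^\La(X,Y)}^{1/4},\qquad\beta(X,y)=\sup\E\norm{\cN_yR_z^\La\phi_X}^{1/4}.
\]
The suprema run over nonreal $z$ with $\Rea z\le E$ and over finite intervals $\La$ containing the sites involved. Both quantities are invariant under translations and reflections, and $\gamma\le C$ by \eqref{eq:apriori}.

\subsection{Configurations of large diameter}

\begin{lemma}\label{lem:diam}
Let $X\in\cC$ and $D=\diam X$. For every nonempty $Y$,
\[
\gamma(X,Y)\le C(1+D)^\xi\e^{-c\min\{D,\,d_H(X,Y)\}}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:apriori} we may assume that $D$ is large and $d=d_H(X,Y)\ge1$. Let $J=\La\cap[\min X-D,\max X+D]$. For $X\subset\Theta\subset J$, let $\partial\Theta$ be the set of sites of $\Theta$ adjacent to $\La\setminus\Theta$. Then $(H^\La-z)R_z^\Theta\phi_X=\phi_X+u$, where $u$ consists of the hops out of $\Theta$. The vector $u$ has no particles outside $[J]_1$, so
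\begin{equation}\label{eq:geo}
\abs{G^\La_z(Y,X)}\le\abs{G^\Theta_z(Y,X)}+\norm{P_+^{\La\setminus[J]_1}R^\La_{\bar z}\phi_Y}\sum_{x\in\partial\Theta}\norm{\cN_xR_z^\Theta\phi_X},
\end{equation}
with $G^\Theta_z(Y,X)=0$ if $Y\not\subset\Theta$.

Suppose that $\abs X\ge D/2$, and take $\Theta=J$. By Chebyshev's inequality, outside an event of probability at most
\[
\abs J^{2k}\e^{E+1}(\E\,\e^{-\lambda_0\omega_0})^{D/2}\le C\e^{-cD},
\]
every $U\in\cC$ in $J$ with $\abs U=\abs X$ satisfies $\lambda\sum_{x\in U}\omega_x\ge E+1$. Lemma \ref{lem:CT} with $\cU=0$ and $b=E+1$ then gives $\abs{G^\Theta_z(Y,X)}\le\e^{-ad}$ and $\norm{\cN_xR_z^\Theta\phi_X}\le\e^{-aD}$ for $x\in\partial\Theta$. We conclude by \eqref{eq:geo} and \eqref{eq:vec}. The exceptional event contributes at most $C\e^{-cD}$, by \eqref{eq:apriori} and the Cauchy--Schwarz inequality.

Suppose now that $\abs X<D/2$. Then $X$ has a gap of more than $D/(2k)$ sites. Remove the middle site of this gap from $J$. This leaves $\Theta=J_1\cup J_2$, where both intervals meet $X$ and $\dist(\partial\Theta,X)\ge D/(4k)-1$. By Lemma \ref{lem:spect},
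\[
\E\norm{\cN_xR_z^\Theta\phi_X}^{1/2}\le CD^\xi\e^{-cD}\quad\text{for }x\in\partial\Theta.
\]
If $G_z^\Theta(Y,X)\ne0$, then $Y$ also meets both intervals. One of the two configurations has a particle at a site $x$ such that the other has none in $[x]_{d-1}$. By the symmetry of $G$, Lemma \ref{lem:spect} gives $\E\abs{G^\Theta_z(Y,X)}^{1/2}\le CD^\xi\e^{-cd}$. Now use \eqref{eq:geo}, \eqref{eq:vec} and the Cauchy--Schwarz inequality.
\end{proof}

It is essential that the next bounds involve no volume factor.

\begin{lemma}\label{lem:beta}
Let $X\in\cC$ and $L=\dist(y,X)\ge\max\{1,\diam X\}$. For $0\le n\le L$,
\begin{equation}\label{eq:beta1}
\beta(X,y)\le C\e^{-cn}+C\sum_{U\in\cC,\ U\subset[y]_n}\e^{-\frac a4\dist(y,U)}\gamma(U,X).
\end{equation}
Moreover,
\begin{equation}\label{eq:beta2}
\beta(X,y)\le C\e^{-c\diam X}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:res} and Lemma \ref{lem:CT},
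\[
\beta(X,y)\le\e^{-aL/4}+C\sum_{U\in\cC}\e^{-\frac a4\dist(y,U)}\gamma(U,X).
\]
Let $j(U)=\max_{u\in U}\abs{u-y}$. At most $(2j+1)^{2k}$ terms have $j(U)=j$, so \eqref{eq:beta1} follows once we show that each of them is at most $C\e^{-cj}$.

This is clear if $\dist(y,U)\ge j/8$. Otherwise $7j/8\le\diam U\le2j$, and we claim that $d_H(U,X)\ge j/8$. If $j\le4L$, the point of $U$ nearest to $y$ is at distance at least $L/2$ from $X$. If $j>4L$, the point of $U$ farthest from $y$ is at distance at least $j/2$ from $X\subset[y]_{2L}$. This proves the claim, and Lemma \ref{lem:diam} applied to $U$ gives the bound.

For \eqref{eq:beta2} take $n=\lfloor\frac12\diam X\rfloor$. Every $U\subset[y]_n$ has $d_H(U,X)\ge\frac12\diam X$, so Lemma \ref{lem:diam} applied to $X$ bounds the sum in \eqref{eq:beta1}.
\end{proof}

\subsection{The hard wall}

\begin{lemma}\label{lem:wall}
There is a sequence $\varepsilon(n)\to0$ with the following property. If $X\in\cC$ and $Y$ contains a site $y$ with $\dist(y,X)\ge\diam X+n+1$, then $\gamma(X,Y)\le\varepsilon(n)$.
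\end{lemma}

\begin{proof}
By symmetry we may assume $y>\max X$ and $\eta=\Ima z>0$. Let $\pi_X,\pi_Y$ be the projections onto $\phi_X,\phi_Y$, and set
\[
B=\eta+\pi_X+\pi_Y,\quad A=H^\La-\Rea z-iB,\quad\psi=A^{-1}B^{1/2}\phi_X,\quad F=\phi_X+2iB^{1/2}\psi .
\]
Allow one variable $\omega_m$ to be complex, with $\Ima\omega_m\le0$. Then $F$ is analytic in $\omega_m$, and taking the imaginary part of $\scal{\psi,A\psi}$ gives
\[
\norm F^2=1+4\lambda(\Ima\omega_m)\norm{\cN_m\psi}^2 .
\]
So $\norm F\le1$, with equality for a real field.

\emph{Step 1: an imaginary field is a wall.} Let $y-n<m\le y$ and $\La_m=\La\cap(-\infty,m)$. Define $\psi^m$ and $F^m$ like $\psi$ and $F$, with $A$ compressed to $\cH_{\La_m}$. Then $F^m$ is a unit vector that depends only on $(\omega_x)_{x<m}$, and $\scal{\phi_Y,F^m}=0$. Explicitly,
\[
\psi^m=(1+\eta)^{1/2}\big(1-iG_z^{\La_m}(X,X)\big)^{-1}R_z^{\La_m}\phi_X,\qquad\abs{1-iG_z^{\La_m}(X,X)}\ge1 .
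\]
We have $A\psi^m=B^{1/2}\phi_X+u$, where $u=-\frac1{2\Delta}\sigma_{m-1}^+\sigma_m^-\psi^m\in\Ran\cN_m$. Moreover $\E\norm u^{1/4}\le C$. This follows from \eqref{eq:beta2} if $\eta\le1$, and from $\norm{R_z}\le1/\eta$ otherwise.

Put $\omega_m=-iK$ with $K\ge1$, and let $v=\psi^m-\psi=A^{-1}u$. Then
\[
\norm{B^{1/2}v}^2+\lambda K\norm{\cN_mv}^2=-\Ima\scal{v,u}\le\norm{\cN_mv}\norm u .
\]
Hence, whatever the field to the right of $m$,
\begin{equation}\label{eq:wall}
\big\lVert F|_{\omega_m=-iK}-F^m\big\rVert\le\min\{2,(\lambda K)^{-1/2}\norm u\}\le CK^{-1/8}\norm u^{1/4}.
\end{equation}

\emph{Step 2: a site of small influence.} Let $M_j=\E(F\mid\omega_x,\ x\le j)$. The increments of this martingale are orthogonal, so there is a nonrandom $m\in(y-n,y]$ with $\E\norm{M_m-M_{m-1}}^2\le1/n$.

Fix $(\omega_x)_{x<m}$. Averaging $F$ over $(\omega_x)_{x>m}$ extends $\Phi=\frac12(M_m-M_{m-1})$ to an analytic function of $\omega_m$ in the lower half-plane, with $\norm\Phi\le1$. Thus $\ln\norm\Phi$ is subharmonic and nonpositive. The Poisson kernel at $-iK$ dominates $\kappa\rho$, where
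\[
\kappa=\frac{K}{\pi(K^2+1)\norm\rho_\infty}\in(0,1).
\]
Therefore
\[
\ln\norm{\Phi(-iK)}\le\kappa\int\ln\norm\Phi\,d\mu\le\kappa\ln\int\norm\Phi\,d\mu .
\]
By Jensen's inequality $\E\norm{\Phi(-iK)}\le n^{-\kappa/2}$. Combining this with \eqref{eq:wall}, we get
\[
\E\norm{M_{m-1}-F^m}\le2n^{-\kappa/2}+CK^{-1/8}=:\delta .
\]
With $K=(1+\ln n)^{1/2}$ we have $\delta\to0$ as $n\to\infty$.

\emph{Step 3: conclusion.} Both $F$ and $F^m$ are unit vectors, and $F^m$ depends only on $(\omega_x)_{x<m}$. Hence
\[
\E\abs{\scal{\phi_Y,F}}^2\le\E\norm{F-F^m}^2=2\Rea\E\scal{F^m,F^m-M_{m-1}}\le2\delta .
\]
Let $\mathbf g$ be the $2\times2$ block of $R_z^\La$ on $\phi_X,\phi_Y$. The same block of $A^{-1}$ is $(1-i\mathbf g)^{-1}\mathbf g$, so
\[
\scal{\phi_Y,F}=2i(1+\eta)\,G_z^\La(Y,X)/\det(1-i\mathbf g).
\]
Thus $\abs{G_z^\La(Y,X)}\le\abs{\scal{\phi_Y,F}}(1+\norm{\mathbf g})^2$. H\"older's inequality and \eqref{eq:apriori} with $s=4/7$ give $\E\abs{G_z^\La(Y,X)}^{1/4}\le C\delta^{1/8}$.
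\end{proof}

For $L\ge1$ define
\[
b(L)=\sup\big\{\beta(X,y):\ X\in\cC,\ \dist(y,X)\ge\max\{L,\diam X\}\big\}.
\]
Fix $n$ in \eqref{eq:beta1}. The sum has at most $(2n+1)^{2k}$ terms. Each tends to zero uniformly as $L\to\infty$, by Lemma \ref{lem:wall} with $U$ in the role of $X$. Since $n$ is arbitrary,
\begin{equation}\label{eq:b}
\lim_{L\to\infty}b(L)=0 .
\end{equation}

\subsection{Exponential decay}

\begin{lemma}\label{lem:fact}
If $\max X<m<\min Y$, then $\gamma(X,Y)\le C\beta(X,m-1)\beta(Y,m+1)$.
\end{lemma}

\begin{proof}
Let $\La_\mp$ be the parts of $\La$ to the left and right of $m$, and put $\psi_-=R_z^{\La_-}\phi_X$ and $\psi_+=R_{\bar z}^{\La_+}\phi_Y$. Then
\[
R_z^\La\phi_X=\psi_--R_z^\La u_-,\qquad R_{\bar z}^\La\phi_Y=\psi_+-R_{\bar z}^\La u_+,
\]
where $u_\pm\in\Ran\cN_m$ and $\norm{u_\pm}\le\norm{\cN_{m\pm1}\psi_\pm}$. Since $\scal{\phi_Y,\psi_-}=\scal{\psi_+,u_-}=0$, we get $G_z^\La(Y,X)=\scal{u_+,R_z^\La u_-}$. The vectors $u_-$ and $u_+$ and the variable $\omega_m$ are independent. Apply Lemma \ref{lem:apriori}.
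\end{proof}

\begin{lemma}\label{lem:exp}
If $Y\in\cC$ and $\dist(y,Y)\ge\max\{1,\diam Y\}$, then $\beta(Y,y)\le C\e^{-c\dist(y,Y)}$.
\end{lemma}

\begin{proof}
We may assume $\min Y=0$ and $y=-L<0$. Put $D=\diam Y$ and $\varphi(L)=\beta(Y,-L)$. Let $L_0\in\N$ and suppose $L\ge2D+2L_0+4$.

Apply \eqref{eq:beta1} with $n=\lfloor L/10\rfloor$. For a term $U$ with $j=\max_{u\in U}\abs{u-y}$, use Lemma \ref{lem:fact} at $m=y+3j+L_0+1$. Then
\[
\dist(m-1,U)\ge\max\{L_0,\diam U\},\qquad-(m+1)=L-3j-L_0-2\ge\max\{1,D\}.
\]
Since $\dist(y,U)+\diam U\ge j$, the bound \eqref{eq:beta2} gives
\[
\e^{-\frac a4\dist(y,U)}\beta(U,m-1)\le\min\{b(L_0),C\e^{-cj}\}.
\]
Take the geometric mean of the two bounds and sum over $U$. We obtain
\[
\varphi(L)\le C_1\e^{-c_1L}+C_1b(L_0)^{1/2}\sum_{0\le j\le L/10}\e^{-c_1j}\varphi(L-3j-L_0-2),
\]
with $C_1,c_1$ independent of $Y$ and $L_0$. We may also assume, by \eqref{eq:beta2}, that $\varphi\le C_1\e^{-c_1D}$.

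By \eqref{eq:b} we can fix $L_0$ with $C_1b(L_0)^{1/2}\sum_{j\ge0}\e^{-c_1j/2}\le\frac14$. Choose $0<\theta\le c_1/6$ with $\e^{\theta(L_0+2)}\le2$. Then $\varphi(L)\le4C_1\e^{-\theta L}$ for $\max\{1,D\}\le L<2D+2L_0+4$. The recursion extends this bound to all larger $L$ by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
Let $X,Y\in\cC$ lie in $\La$, with $d=d_H(X,Y)\ge1$. By symmetry we may assume $d=\dist(y,Y)$ for some $y\in X$. If $\diam Y\le d$, then $\gamma(X,Y)\le\beta(Y,y)\le C\e^{-cd}$. Otherwise Lemma \ref{lem:diam} gives $\gamma(X,Y)\le C\abs\La^\xi\e^{-cd}$. Interpolating with \eqref{eq:apriori} at $s=3/4$, we get
\[
\E\abs{G_z^\La(X,Y)}^{1/2}\le C\abs\La^\xi\e^{-c\,d_H(X,Y)}\quad\text{for all }X,Y\in\cC\text{ in }\La .
\]
Now use both identities in \eqref{eq:res} and Lemma \ref{lem:CT}:
\[
\norm{\cN_xR_z^\La P_+^{[x]_r}}\le\e^{-ar}+C\sum_{X,Y\in\cC}\e^{-a\dist(x,X)}\big(\delta_{XY}+\abs{G_z^\La(X,Y)}\big)\e^{-a(r-\dist(x,Y))_+}.
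\]
There are at most $\abs\La^{4k}$ terms, and $\dist(x,X)+d_H(X,Y)+(r-\dist(x,Y))_+\ge r$. This proves $(\mathrm Q_E)$ and completes the induction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:loc}]
We use the following result \cite[Theorems 2.4 and 2.6]{EK25}, stated there for all $\Delta>1$ and $\lambda>0$. Let $0<s<\frac13$, $q\in\frac12\N$, and $I=(-\infty,(q+\frac14)(1-\frac1\Delta))$. For finite $D\subset\Z$, let $d^D(X,Y)$ be the Hausdorff distance in the graph metric of $D$, set equal to $\infty$ if $\abs X\ne\abs Y$. Suppose that
\[
\sup_{\Rea z\in I}\E\abs{G_z^D(X,Y)}^s\le C\abs D^C\e^{-c\,d^D(X,Y)}
\]
for all finite $D$ and nonempty $X,Y\subset D$. Then \eqref{eq:dyn} holds with $\chi_I$ in place of $\chi_{[0,E]}$, and $H^\Z$ almost surely has pure point spectrum in $I$.

We verify the hypothesis with $s=1/4$. If $d=d^D(X,Y)=\infty$, the Green function vanishes. If $1\le d<\infty$, one configuration contains a site $x$ such that the other avoids $[x]_{d-1}\cap J$, where $J$ is the component of $x$ in $D$. The bound then follows from Theorem \ref{thm:loc} and the last statement of Lemma \ref{lem:spect}. The case $d=0$ is \eqref{eq:apriori}, and Fatou's lemma covers real $z$. Since $q$ is arbitrary, the corollary follows.
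\end{proof}

\section{Proof of slow propagation of information}\label{sec:prop}

In this section $\La$ is a finite or infinite interval, $H=H^\La$, and $E\ge0$.

\subsection{Removing the volume}

\begin{lemma}\label{lem:inf}
For $x\in\La$, $r\ge0$, $\Rea z\le E$ and $0<\eta=\abs{\Ima z}\le1$,
\[
\E\norm{\cN_xR_z^\La P_+^{[x]_r}}\le C\eta^{-2}\e^{-cr}.
\]
\end{lemma}

\begin{proof}
Assume $\Ima z>0$. For $j=1,\dots,n$ let $\La_j=\La\cap[x]_j$ and $\Gamma_j=H-H^{\La_j}-H^{\La\setminus\La_j}$. Let $v_j$ be the minimum of $\omega$ over the four sites $x\pm j$, $x\pm(j+1)$. If $\phi$ is a unit vector and $\psi=R_z\phi$, then \eqref{eq:pos} gives
\[
\sum_jv_j\norm{\Gamma_j\psi}^2\le8\scal{\psi,V\psi}\le\tfrac8\lambda\scal{\psi,H\psi}\le C\eta^{-2}.
\]
So $\norm{\Gamma_j\psi}\le C\eta^{-1}(\sum_iv_i)^{-1/2}$ for some $j$, which may depend on $\phi$. Let $f_j(\zeta)=\norm{\cN_xR_\zeta^{\La_j}P_+^{[x]_r}}$. The resolvent identity for this $j$ and the spectral theorem for $H^{\La\setminus\La_j}\ge0$ yield
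\[
\norm{\cN_xR_z^\La P_+^{[x]_r}}\le\max_{j\le n}\sup_{\nu\ge0}f_j(z-\nu)+C\eta^{-2}\Big(\sum_iv_i\Big)^{-1/2}.
\]
By convexity, $\E(\sum_iv_i)^{-1/2}\le n^{-1/2}\E v_1^{-1/2}\le Cn^{-1/2}$.

If $\Rea(z-\nu)\le-1$, then $f_j(z-\nu)\le\e^{-ar}$ by \eqref{eq:base}. Otherwise we use $f_j(z-\nu)\le1/\eta$ and the subharmonicity of $f_j^{1/2}$ to get
\[
f_j(z-\nu)\le\eta^{-1/2}f_j(z-\nu)^{1/2}\le C\eta^{-5/2}\int_{[-2,E+1]\times[\eta/2,3\eta/2]}f_j^{1/2}.
\]
The right side does not depend on $\nu$, and by $(\mathrm Q_{E+1})$ its expectation is at most $C\eta^{-3/2}n^\xi\e^{-cr}$. Altogether we obtain the bound $C\eta^{-2}(n^{\xi+1}\e^{-cr}+n^{-1/2})$. Take $n=\lceil\e^{cr/(2\xi+2)}\rceil$.
\end{proof}

Let $f$ be smooth and supported in $[-1,E]$. The Helffer--Sj\"ostrand formula \cite{HeSj} represents $f(K)$, for self-adjoint $K$, as $\int(K-z)^{-1}d\tilde f(z)$. The measure $d\tilde f$ can be chosen with support in $[-1,E]\times[-1,1]$ and with $\int\abs{\Ima z}^{-3}\abs{d\tilde f}\le C\norm f_{C^4}$. Lemma \ref{lem:inf} therefore gives
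\begin{equation}\label{eq:f1}
\E\norm{\cN_xf(H)P_+^{[x]_r}}\le C\norm f_{C^4}\e^{-cr}.
\end{equation}
Let $\tH$ be obtained from $H$ by deleting at most two bonds, and let $S$ be the set of their endpoints. Since $R_z-(\tH-z)^{-1}=(\tH-z)^{-1}(\tH-H)R_z$, we also get
\begin{equation}\label{eq:f2}
\E\norm{(f(H)-f(\tH))P_+^{[S]_r}}\le C\norm f_{C^4}\e^{-cr}.
\end{equation}

\subsection{Empty windows}
Let $k$ be as in Section \ref{sec:key} and let $r\in\N$. For $i=1,\dots,k+1$ and $p=1,2,3$ define
\[
W_i^p=[\cX]_{(9i+p)r}\setminus[\cX]_{(9i-p)r},\qquad Z_i^p=P_+^{W_i^p}.
\]
The next lemma is a volume-independent version of \cite[Lemma 3.2]{EK24}.

\begin{lemma}\label{lem:window}
$\E\norm{P_E\prod_{i=1}^{k+1}(1-Z_i^3)}\le C\e^{-cr}$.
\end{lemma}

\begin{proof}
Let $\Pi=\prod_i(1-Z_i^3)$. Call $X$ \emph{spread} if $\dist(X,W_i^3)<r$ for every $i$. Let $\cU=0$ on spread configurations and $\cU=E+1$ on all others. The configurations in the range of $\Pi$ are at least $r$ hops from those that are not spread.

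A spread configuration has $k+1$ particles in $W=\bigcup_i[W_i^3]_r$ at mutual distances greater than $r$. So either it has more than $k$ clusters, or it contains an interval of $r$ sites with an endpoint in $W$. There are at most $Cr$ such intervals. Outside an event of probability $C\e^{-cr}$, the sum of $\lambda\omega_x$ over each of them is at least $E+1$, and then $\frac g2\cW+\lambda V+\cU\ge E+1$.

In this case, differentiating $\e^{-u(H+\cU)}\e^{uH}P_E$ in each particle sector gives
\[
P_E=\int_0^\infty\e^{-u(H+\cU)}\,\cU\,\e^{uH}P_E\,du .
\]
Lemma \ref{lem:CT} yields $\norm{\Pi P_E}\le(E+1)\e^{-ar}$.
\end{proof}

\subsection{The approximating observable}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $r=\lfloor\ell/(9k+12)\rfloor$. If $r=0$, take $T_t=0$. Otherwise choose $\vartheta\in C_c^\infty((-E-1,E+1))$ with $\vartheta=1$ on $[-E,E]$, and write $\vartheta(\nu)=\int\e^{iu\nu}\hat\vartheta(u)\,du$. For self-adjoint $K\ge0$ set
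\[
S(K)=\int\e^{i(t+u)K}T\e^{-i(t+u)K}\hat\vartheta(u)\,du .
\]
In the spectral representation of $K$, this multiplies the part of $T$ with energy transfer $\nu$ by $\vartheta(\nu)\e^{it\nu}$. Hence $\norm{S(K)}\le C$, the operator $S(K)$ changes the energy by less than $E+1$, and
\begin{equation}\label{eq:PSP}
P_ES(H)P_E=P_E\tau_t(T)P_E .
\end{equation}
For $j=1,2,3$ fix a smooth $\Psi_j$ with values in $[0,1]$, equal to $1$ on $[0,j(E+2)]$ and supported in $[-1,j(E+2)+1]$. Put $f_j(\nu)=\Psi_j(\nu)\e^{i(t+u)\nu}$. Then for $j=1,2$,
\begin{equation}\label{eq:filter}
S(K)\Psi_j(K)=\Psi_{j+1}(K)S(K)\Psi_j(K)=\int f_{j+1}(K)\,T\,\bar f_j(K)\,\hat\vartheta(u)\,du .
\end{equation}
Define $\La_i=\La\cap[\cX]_{9ir}$, $\tH_i=H^{\La_i}+H^{\La\setminus\La_i}$, and
\[
S_i=S(H^{\La_i})\Psi_2(H^{\La_i}),\qquad\Pi_i=Z_i^3\prod_{j<i}(1-Z_j^3),\qquad T_t=\sum_{i=1}^{k+1}\Pi_iS_i .
\]
Then $T_t$ is supported in $[\cX]_\ell\cap\La$ and $\norm{T_t}\le C$.

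Write $A\approx B$ if $\E\norm{A-B}\le C\scal t^4\scal u^4\e^{-cr}$, with the factor $\scal u^4$ omitted when $u$ does not occur. Such relations can be integrated against $\hat\vartheta$. Fix $i$ and drop it from $Z_i^p$. Let $f$ be one of $f_j,\bar f_j,\Psi_j$. Use \eqref{eq:f1} and \eqref{eq:f2} at energy $3E+7$, summing the former over $x\in W_i^p$, and take adjoints. This gives
\begin{align}
Z^{p+1}f(K)&\approx Z^{p+1}f(K)Z^p&&\text{for }K\in\{H,H^{\La_i}\},\ p=1,2,\label{eq:A}\\
Z^pf(H)&\approx Z^pf(\tH_i)&&\text{for }p=1,2,3.\label{eq:B}
\end{align}
Since $T$ commutes with $Z^2$,
\begin{align*}
Z^3f_2(H)T\bar f_1(H)&\approx Z^3f_2(H)TZ^2\bar f_1(H)\approx Z^3f_2(H)TZ^2\bar f_1(\tH_i)\\
&\approx Z^3f_2(H)T\bar f_1(\tH_i)\approx Z^3f_2(\tH_i)T\bar f_1(\tH_i).
\end{align*}
We have $S(\tH_i)=S(H^{\La_i})$. Also $\Psi_1(\tH_i)=\Psi_2(H^{\La_i})\Psi_1(\tH_i)$, because $0\le H^{\La_i}\le\tH_i$ and these operators commute. So \eqref{eq:filter} gives
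\[
Z^3S(H)\Psi_1(H)\approx Z^3S_i\Psi_1(\tH_i).
\]
Next, apply \eqref{eq:A} with $K=H^{\La_i}$ to both functions in \eqref{eq:filter} with $j=2$. This gives $Z^3S_i\approx Z^3S_iZ^1$. Using $\Psi_1(H)P_E=P_E$ and \eqref{eq:B}, we conclude that
\[
Z^3S(H)P_E\approx Z^3S_iZ^1\Psi_1(\tH_i)P_E\approx Z^3S_iZ^1P_E\approx Z^3S_iP_E .
\]
Now $\Pi_i=\Pi_iZ_i^3$ and $\sum_i\Pi_i=1-\prod_i(1-Z_i^3)$. By \eqref{eq:PSP} and Lemma \ref{lem:window},
\[
P_E(\tau_t(T)-T_t)P_E=P_E\prod_i(1-Z_i^3)S(H)P_E+\sum_iP_E\Pi_i(S(H)-S_i)P_E\approx0 .
\]
The left side is also bounded by a constant. Since $\min\{1,\scal t^4\e^{-cr}\}\le\scal t\e^{-cr/4}$, we obtain \eqref{eq:main}.
\end{proof}

\section{Proof of the optimality of the logarithm}\label{sec:sharp}

In this section constants may depend on $\Delta$ and $\lambda$, the scale $\ell$ is large, and $H=H^\Z$. The spectrum of the sectors with at most two particles lies in $[0,4+2\lambda]$, so \eqref{eq:dyn} applies to them with no restriction on the energy. We shall place two distant states at the top of the one-particle spectrum. There the energy shift caused by their interaction has a definite sign, and this makes it possible to bound it from below.

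Let $\La=[0]_{\ell^2}$, $J_\pm=[\pm4\ell]_\ell$ and $K_\pm=[\pm4\ell]_{3\ell}$. Denote by $H_N^J$ the restriction of $H^J$ to $N$ particles.

\begin{lemma}\label{lem:two}
With probability at least $c\ell^{-8}$ the following holds. The two largest eigenvalues of $H_1^\La$ exceed all the others by at least $\ell^{-11}$. They can be labeled $e_\pm$ so that the corresponding real normalized eigenvectors satisfy $\norm{\varphi_\pm-\chi_{K_\pm}\varphi_\pm}\le\e^{-c\ell}$.
\end{lemma}

\begin{proof}
For an interval $J$, the operator $H_1^J$ is an Anderson Hamiltonian. Its eigenvalues are simple, and Wegner's estimate \cite{Weg} gives $\P\{\sigma(H_1^J)\cap I\ne\emptyset\}\le C\abs J\abs I$ for real intervals $I$. Let $e(J)$ be its largest eigenvalue. Choose $e_*$ with $\P\{e(J)>e_*\}=\ell^{-3}$ for $\abs J=2\ell+1$. Let $\fn(\omega)$ be the number of eigenvalues of $H_1^\La$ above $e_*$.

Call $\omega$ \emph{regular} if two conditions hold:
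\begin{enumerate}
\item $H_1^\La$ has no eigenvalue within $\ell^{-11}$ of $e_*$.
\item Each normalized eigenvector $\varphi$ has an interval $I_\varphi\subset\La$ of $2\ell+1$ sites such that $\tilde\varphi=\chi_{I_\varphi}\varphi$ satisfies $\norm{\varphi-\tilde\varphi}\le\e^{-c\ell}$.
\end{enumerate}
By \eqref{eq:dyn}, outside an event of probability $\e^{-c\ell}$ all eigenvectors obey $\abs{\varphi(x)\varphi(y)}\le\e^{-c\ell}$ for $\abs{x-y}>\ell$. Taking $x$ to be a maximum point of $\abs\varphi$ gives (2). With Wegner's estimate, $\omega$ is regular outside an event of probability $C\ell^{-9}$.

Suppose $\omega$ is regular and $\varphi$ has eigenvalue $e>e_*$, so that $e\ge e_*+\ell^{-11}$. Then $\norm{(H_1^\La-e)\tilde\varphi}\le C\e^{-c\ell}$ for \emph{every} field that agrees with $\omega$ on $I_\varphi$. By the min-max principle, $n\le3$ almost orthonormal vectors of this kind force $\fn\ge n$ for that field. Also $e(I_\varphi)>e_*$, and hence $\P\{\fn\ge1\}\le C\ell^{-9}+C\ell^2\ell^{-3}\le\frac12$.

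Let $\omega'$ be an independent copy of $\omega$. For $0\le i,j\le2\ell+1$, let $\omega^{i,j}$ equal $\omega'$ on the first $i$ sites of $J_-$ and the first $j$ sites of $J_+$, and $\omega$ elsewhere. Each $\omega^{i,j}$ has the law of $\omega$. With probability at least $\frac12\ell^{-6}-C\ell^{-7}$, we have $\fn(\omega)=0$, the field $\omega'$ satisfies $e(J_\pm)>e_*$ for both signs, and all $\omega^{i,j}$ are regular. Assume that this event occurs.

Changing the field at one site is a rank-one perturbation, so it changes $\fn$ by at most one. Since $\fn(\omega^{2\ell+1,0})\ge1$, there is $i$ with $\fn(\omega^{i,0})=1$. Let $\varphi$ be the corresponding top eigenvector. The interval $I_\varphi$ meets $J_-$, because $\fn(\omega)=0$, and so $I_\varphi\subset K_-$. Testing with $\tilde\varphi$ and the top eigenvector on $J_+$ shows that $\fn(\omega^{i,2\ell+1})\ge2$. Hence $\fn(\omega^{i,j})=2$ for some $j$.

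Consider the intervals of the two top eigenvectors for $\omega^{i,j}$. Each meets $J_-$ or $J_+$, again because $\fn(\omega)=0$. They cannot both meet $J_-$, since then $\fn(\omega^{i,0})\ge2$. They cannot both meet $J_+$, since together with $\tilde\varphi$ they would give $\fn(\omega^{i,j})\ge3$. So one lies in $K_-$ and the other in $K_+$, and $\omega^{i,j}$ has the required property. There are $(2\ell+2)^2$ pairs $(i,j)$, and the lemma follows from a union bound.
\end{proof}

\begin{lemma}\label{lem:shift}
On the event of Lemma \ref{lem:two}, $H_2^\La\le e_-+e_+-\e^{-C_0\ell}$ for some constant $C_0$.
\end{lemma}

\begin{proof}
Let $\cV$ be the projection onto adjacent pairs. Then $H_2^\La+\cV$ is the Hamiltonian of two free fermions with one-particle operator $H_1^\La$. Its top eigenvalue $e_-+e_+$ is simple, with a gap of at least $\ell^{-11}$. The normalized eigenvector is
\[
\Phi_0(\{x,y\})=\varphi_-(x)\varphi_+(y)-\varphi_+(x)\varphi_-(y),\qquad x<y .
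\]
By the Perron--Frobenius theorem, $(-1)^{x+y}\Phi_0(\{x,y\})$ has constant sign. The eigenvalue equation then gives $\abs{\Phi_0(X')}\le(4+4\lambda\Delta)\abs{\Phi_0(X)}$ whenever $X$ and $X'$ differ by a hop. Some $X$ with one particle in each of $K_\pm$ has $\abs{\Phi_0(X)}\ge c/\ell$, and it is at most $14\ell$ hops from an adjacent pair. Therefore $\norm{\cV\Phi_0}\ge\e^{-C\ell}$.

Let $\psi$ be a unit vector and $\psi^\perp$ its component orthogonal to $\Phi_0$. Then $\psi$ is within $\sqrt2\norm{\psi^\perp}$ of a unimodular multiple of $\Phi_0$, so $\norm{\cV\Phi_0}\le\norm{\cV\psi}+\sqrt2\norm{\psi^\perp}$. Hence
\[
\scal{\psi,(e_-+e_+-H_2^\La)\psi}\ge\ell^{-11}\norm{\psi^\perp}^2+\norm{\cV\psi}^2\ge\tfrac13\ell^{-11}\norm{\cV\Phi_0}^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $t_*=4\e^{C_0\ell}$. For $X\subset[0]_{7\ell}$ with $\abs X\le2$, Duhamel's formula and \eqref{eq:dyn} give
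\[
\E\sup_{\abs t\le t_*}\norm{(\e^{itH}-\e^{itH^\La})\phi_X}\le t_*\sum_{y=\pm\ell^2}\E\sup_{u\in\R}\norm{\cN_y\e^{iuH^\La}\phi_X}\le Ct_*\e^{-c\ell^2}.
\]
So there is an event $\mathcal E$ with $\P(\mathcal E)\ge c\ell^{-8}$ on which the conclusion of Lemma \ref{lem:two} holds and all these suprema are at most $\e^{-\ell}$.

On $\mathcal E$ put $A_\pm=\sum_{x\in K_\pm}\varphi_\pm(x)\sigma_x^-$ and $\Phi=A_-A_+\Omega$. Then $\norm{A_\pm}\le C\ell^{1/2}$ and $\norm\Phi=1-O(\e^{-c\ell})$. For $\abs t\le t_*$ we have $\e^{itH}A_\pm\Omega=\e^{ite_\pm}A_\pm\Omega+O(\e^{-c\ell})$. Since $H\Omega=0$,
\begin{align*}
[\tau_t(A_-),A_+]\Omega&=\e^{itH}A_-\e^{-itH}A_+\Omega-A_+\e^{itH}A_-\Omega\\
&=\e^{ite_-}\big(\e^{it(H_2^\La-e_--e_+)}-1\big)\Phi+O(\e^{-c\ell}).
\end{align*}
By Lemma \ref{lem:shift}, the average of $\e^{it(H_2^\La-e_--e_+)}$ over $[0,t_*]$ has norm at most $\frac12$. Therefore
\begin{equation}\label{eq:avg}
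\frac1{t_*}\int_0^{t_*}\norm{[\tau_t(A_-),A_+]\Omega}\,dt\ge\tfrac13\quad\text{on }\mathcal E .
\end{equation}

On the other hand, let $x\in K_-$, let $T'$ be supported in $[x]_\ell$, and put $D=\tau_t(\sigma_x^-)-T'$. Let $\Pi_N$ be the projection onto $N$ particles, so $\Pi_N\le P_E$ for $N\le2$. The observable $T'$ commutes with $A_+$, and $[\tau_t(\sigma_x^-),A_+]\Omega$ is a two-particle vector. Hence
\[
[\tau_t(\sigma_x^-),A_+]\Omega=\Pi_2D\Pi_1A_+\Omega-A_+\Pi_1D\Pi_0\Omega ,
\]
and this vector has norm at most $2\norm{A_+}\norm{P_EDP_E}$. It follows that
\[
\norm{[\tau_t(A_-),A_+]\Omega}\le C\ell^{1/2}\sum_{x\in K_-}\cD_x(t,\ell).
\]
Insert this in \eqref{eq:avg}, take expectations, and use translation invariance:
\[
\frac1{t_*}\int_0^{t_*}\E\,\cD_0(t,\ell)\,dt\ge c\,\ell^{-3/2}\,\P(\mathcal E)\ge c\,\ell^{-19/2}.
\]
For large $\ell$ the right side exceeds $\ell^{-10}$, which proves the theorem.
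\end{proof}

\end{document}
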